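# A polynomial-time algorithm for global bicut and global multiway cut in digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every fixed $k$ one can find in polynomial time a lightest set of edges in a digraph whose deletion leaves $k$ mutually unreachable vertices. For $k=2$ this settles the complexity of the global bicut problem.

## 1 Introduction

Most cut problems come in two versions: the vertices to be separated are either prescribed or may be chosen freely. In undirected graphs the second, *global*, version can be much easier. Separating three given vertices by a lightest set of edges is NP-hard [8], whereas Goldschmidt and Hochbaum [11] showed that for fixed $k$ a lightest set of edges separating some $k$ vertices can be found in polynomial time.

In digraphs the difficulty begins with two vertices. A *bicut* for $x$ and $y$ is a set of edges meeting every directed path from $x$ to $y$ and every directed path from $y$ to $x$. Finding a lightest bicut for given $x$ and $y$ is NP-hard [10]. The union of two minimum cuts is a $2$-approximation, and under the Unique Games Conjecture no smaller constant factor is possible [6, 13].

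The *global bicut problem* asks for a lightest bicut over all pairs of vertices. It was studied by Bérczi, Chandrasekaran, Király, Lee and Xu, who left open whether it is solvable in polynomial time or NP-hard. They did show that the freedom to choose the pair helps:

**Theorem 1** ([1]). *The global bicut problem has a polynomial-time $(2-\frac1{448})$-approximation algorithm.*

To our knowledge no exact polynomial-time algorithm, nor even an approximation scheme, has been found since. We solve the problem exactly:

**Theorem 2.** *The global bicut problem in digraphs with non-negative rational edge weights can be solved in deterministic polynomial time.*

Our argument is not limited to two vertices. Call a set of vertices an *antichain* if there is no directed path from any of them to another. Turning a prescribed set into an antichain is the directed multiway cut problem, which has a $2$-approximation [15]. We obtain Theorem 2 by solving its global version:

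**Theorem 3.** *Let $D$ be a digraph on $n$ vertices with non-negative rational edge weights, and let $2\le k\le n$. A lightest set of edges whose deletion leaves an antichain of size $k$ can be found deterministically with $O(n^{7k-2})$ maximum-flow computations in networks of polynomial size, and polynomial additional work for each.*

Under the Exponential Time Hypothesis the exponent is optimal up to a constant factor. Theorem 2 also yields an exact algorithm for $(s,*,t)$-linear-3-cut, a second problem whose complexity was left open in [1].

Our approach has a parallel in the canonical tree-of-tangles theorem of Elbracht and Kneip [9]. They work without a submodular order function and use only that, when one corner of two crossing separations is ruled out by extremality, the opposite corner is available. This lets them represent a family of crossing extremal separations by its infimum, and these representatives fit together. Our objective is not submodular either, but it satisfies a corner inequality that allows us to use infima in a similar way. The new ingredient is a number attached to each representative, its *surplus*, which locates it relative to an unknown optimal solution. We do not use any theorem of [9].

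Section 2 introduces our terminology. In Section 3 we show that a suitable set of vertices reduces the problem to a single minimum cut. In Section 4 we find such a set and prove Theorems 2 and 3. Section 5 contains the application to linear cuts and the lower bound.

## 2 Cuts and Multiway Cuts

Let $D=(V,E)$ be a digraph with edge weights $w$, and let $n=|V|\ge k\ge2$. An edge *leaves* a set $S\subseteq V$ if its tail lies in $S$ and its head does not. We write $\delta(S)$ for the set of these edges, and put
$$c(S_1,\dots,S_r):=w\bigl(\delta(S_1)\cup\dots\cup\delta(S_r)\bigr).$$
We shall use the following observation freely: an edge that leaves a set formed from $S_1,\dots,S_r$ by unions and intersections also leaves some $S_i$.

For a single set, $c$ is the usual cut function. It is *submodular*:
$$c(S\cap S')+c(S\cup S')\le c(S)+c(S').$$
A function satisfying the reverse inequality is *supermodular*. Among the sets that contain one given set and avoid another, those minimising $c$ are closed under intersection, and one maximum-flow computation finds the smallest of them.

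A *$k$-cut* is a tuple $(A_1,\dots,A_k)$ of vertex sets in which each $A_i$ contains a vertex $x_i$ lying in no other $A_j$. We call such $x_1,\dots,x_k$ *terminals* of the $k$-cut, and $c(A_1,\dots,A_k)$ its *weight*.

Deleting $\bigcup_i\delta(A_i)$ makes the terminals an antichain. Conversely, if $\{x_1,\dots,x_k\}$ is an antichain in $D-C$, then the sets $A_i$ of vertices reachable from $x_i$ in $D-C$ form a $k$-cut with $\bigcup_i\delta(A_i)\subseteq C$. Our task is therefore to find a lightest $k$-cut.

Given a $k$-cut, let $W$ be the set of vertices lying in at least two of the $A_i$. Replacing each $A_i$ by $A_i\cup W$ preserves the terminals and, by the observation above, does not increase the weight. Hence some lightest $k$-cut is *flat*, meaning that $A_i\cap A_j=W$ whenever $i\ne j$.

A flat $k$-cut divides $V$ into its *top* $W$, its *petals* $A_i\setminus W$, and its *bottom* $Z:=V\setminus\bigcup_iA_i$. The union $K$ of the petals is its *middle*. Top and bottom may be empty. The weight counts the edges from $W$ to $K\cup Z$, those from $K$ to $Z$, and those between different petals. Thus reversing all edges and exchanging top and bottom gives a flat $k$-cut of the same weight in the reversed digraph.

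In Sections 3 and 4 we assume that every ordered pair of distinct vertices is an edge of positive weight. To arrange this, delete loops, merge parallel edges, scale the weights to integers, and add all missing edges with weight $0$. Then replace $w$ by $n^2w+1$. There are fewer than $n^2$ edges, so a lightest $k$-cut for the new weights is also lightest for the old ones.

For $k=2$ the description by sets is the one used in [1]. The case in which the top or the bottom is empty is then the double cut problem, which Bernáth and Pap [3] solved in polynomial time. Guessing a few vertices of an optimal solution and then computing minimum cuts goes back to [11], and was used for hypergraph $k$-cut by Chandrasekaran and Chekuri [4]. Hypergraph $k$-cut and the submodular partition problems treated in [14] minimise the sum of one submodular function over the parts of a partition. In our problem the top, the petals and the bottom play different roles.

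## 3 Submodularity with respect to a set of vertices

If $c(A_1,\dots,A_k)$ were submodular under coordinatewise union and intersection, it would suffice to guess the terminals. This fails already for a single edge $uv$. That edge is counted by $(\{u\},\{u\})$ and not by $(\{u,v\},\emptyset)$, but it is counted by both their union and their intersection.

One can restore submodularity by counting an edge once for every set that it leaves, as in the $2$-approximation for bicut. This overcharges the edges from the top to the bottom. Alternatively one can count an edge once if its tail lies in some $A_i$ and its head lies outside some $A_j$. This overcharges the edges inside petals. We therefore need just enough information to choose the right rule for each edge.

Call $M\subseteq V$ a *guide* for a flat $k$-cut if $M$ contains its middle and is disjoint from its top. The set $M$ may meet the bottom arbitrarily. Knowing a guide and terminals for an optimal solution is enough:

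**Lemma 4.** *Given $M\subseteq V$ and distinct $x_1,\dots,x_k\in M$, one maximum-flow computation finds a $k$-cut that is no heavier than any flat $k$-cut with terminals $x_1,\dots,x_k$ and guide $M$.*

*Proof.* Consider the tuples $(B_1,\dots,B_k)$ with terminals $x_1,\dots,x_k$ for which $B_i\setminus M$ does not depend on $i$. Define a modified weight $c_M$ on them as follows. An edge with both ends in $M$ is counted once for each $B_i$ that it leaves. Any other edge is counted once if it leaves some $B_i$. Clearly $c_M\ge c$.

A flat $k$-cut with these terminals and guide $M$ is such a tuple. Every vertex of $M$ lies in at most one of its sets, so $c_M$ and $c$ agree on it. It thus suffices to minimise $c_M$.

Build a network with distinct nodes $v^1,\dots,v^k$ for each $v\in M$ and a single node $v^1=\dots=v^k$ for each $v\notin M$. For an edge $e=uv$ with both ends in $M$, add the arcs $u^iv^i$ with capacity $w(e)$. For any other edge $e=uv$ use Lawler's gadget [12]: add two nodes $e^-,e^+$, an arc $e^-e^+$ of capacity $w(e)$, and arcs $u^ie^-$ and $e^+v^i$ of infinite capacity for all $i$. The nodes $x_i^i$ are sources, and the nodes $x_i^j$ with $j\ne i$ are sinks.

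Our tuples correspond to the ways of placing the nodes $v^i$, where $v^i$ is on the source side if and only if $v\in B_i$. Fix such a placement. With $e^-$ and $e^+$ placed optimally, the gadget of $e=uv$ contributes $w(e)$ if some $u^i$ is on the source side and some $v^j$ is not, and contributes $0$ otherwise. Since $u$ or $v$ has only one node, the first case occurs exactly when $e$ leaves some $B_i$. A minimum cut of the network therefore minimises $c_M$. $\square$

## 4 Proof of Theorems 2 and 3

It remains to compute a short list of sets that includes a guide for an optimal solution. Throughout this section fix a flat lightest $k$-cut $(A_1,\dots,A_k)$. Let $\mu$ be its weight and $X=\{x_1,\dots,x_k\}$ a set of terminals for it. Let $W$, $K$ and $Z$ be its top, middle and bottom, and put $A:=W\cup K$.

Although two tuples cannot in general be uncrossed coordinatewise, a tuple can always be uncrossed with a single set:

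**Lemma 5.** *For all $B_1,\dots,B_r,S\subseteq V$ we have*
$$c(B_1\cap S,\dots,B_r\cap S)+c\Bigl(S\cup\bigcup_iB_i\Bigr)\le c(B_1,\dots,B_r)+c(S),\tag{1}$$
$$c(B_1\cup S,\dots,B_r\cup S)+c\Bigl(S\cap\bigcap_iB_i\Bigr)\le c(B_1,\dots,B_r)+c(S).\tag{2}$$

*Proof.* In both inequalities, an edge counted on the left is counted at least once on the right. An edge counted by both terms on the left has, for some $i$, its tail in $B_i\cap S$ and its head outside $B_i\cup S$. It is then counted by both terms on the right. $\square$

When one corner is again a $k$-cut, it cannot be lighter than $\mu$. This bounds the opposite corner:

**Lemma 6.** *If $S\subseteq V\setminus X$, then $c(S\cap W)\le c(S)$.*

*Proof.* The tuple $(A_1\cup S,\dots,A_k\cup S)$ is a $k$-cut with terminals $x_1,\dots,x_k$, so its weight is at least $\mu$. Now apply (2) to $A_1,\dots,A_k$ and $S$. $\square$

Our plan is to guess a few vertices of the top and of the bottom, and to use them to assign to each remaining vertex a representative set. The representatives of top vertices will stay inside the top. We then look for a set that avoids the top but meets the representative of every vertex in $K\setminus X$. The vertices whose representatives meet this set will, together with $X$, form a guide.

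We begin by specifying the vertices to be guessed. For $T\subseteq W$ and $R\subseteq Z$ let
$$m(T):=\min\{c(S):T\subseteq S\subseteq W\},\qquad \overline m(R):=\min\{c(S):A\subseteq S\subseteq V\setminus R\}.$$
Let $\theta_j$ be the maximum of $m(T)$ over all $T\subseteq W$ with $|T|\le j$.

Reversing all edges and exchanging top and bottom exchanges $m$ and $\overline m$, as one sees by taking complements. Our algorithm will run on both $D$ and its reverse, so we may assume that some $R\subseteq Z$ with $|R|\le2k$ satisfies $\overline m(R)\ge\theta_{2k}$. Fix this $R$ and put $\Lambda:=\mu-\overline m(R)$. Then
$$\theta_{2k}\le\mu-\Lambda.\tag{3}$$

The $k$ differences $\theta_{j+1}-\theta_j$ with $k\le j<2k$ add up to $\theta_{2k}-\theta_k$. Choose $j$ in this range with the smallest difference, and fix $T\subseteq W$ with $|T|\le j$ and $m(T)=\theta_j$. Then $|T|\le2k-1$ and
$$m(T\cup\{p\})-m(T)\le\frac{\theta_{2k}-\theta_k}{k}\qquad\text{for all }p\in W.\tag{4}$$

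Let $V_0:=V\setminus(X\cup R)$, and call a set $S$ *admissible* if $T\subseteq S\subseteq V_0$. For $v\in V_0$ consider the admissible sets containing $v$ that minimise $c$. These may cross each other and $W$. Much as in [9], we pass to their infimum $F_v$, that is, their intersection. This is again such a minimiser, and we call it the *representative* of $v$. The representatives are compatible with each other and with the top:

**Lemma 7.** *Let $v\in V_0$.*

1. *If $u\in F_v$, then $F_u\subseteq F_v$.*
2. *If $v\in W$, then $F_v\subseteq W$ and $c(F_v)=m(T\cup\{v\})$.*

*Proof.* For the first assertion, $F_u\cup F_v$ is admissible and contains $v$, so $c(F_u\cup F_v)\ge c(F_v)$. By submodularity $c(F_u\cap F_v)\le c(F_u)$. As $F_u\cap F_v$ is admissible and contains $u$, it contains $F_u$.

For the second, $F_v\cap W$ is admissible and contains $v$, and $c(F_v\cap W)\le c(F_v)$ by Lemma 6. Hence $F_v\subseteq W$. Every set between $T\cup\{v\}$ and $W$ is admissible, which gives the value of $c(F_v)$. $\square$

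We next need a way of telling the representatives of top vertices from those of middle vertices. Let
$$Q_v:=\{u\in V_0:F_u=F_v\},$$
so that $v\in Q_v\subseteq F_v$. The *surplus* of $v\in V_0$ is
$$\varepsilon(v):=\min\bigl\{c(U,\,U\setminus Q_v): T\cup\{v\}\subseteq U\subseteq F_v\bigr\}-c(F_v).$$
It measures the extra cost of using part of $Q_v$ as a petal, with $U\setminus Q_v$ as the top.

The surplus can be computed by one more maximum flow. Indeed, an edge from $V\setminus Q_v$ to $Q_v$ is counted by $c(U,U\setminus Q_v)$ exactly when its tail lies in $U$. Any other edge is counted exactly when it leaves $U$. If we move the heads of all edges of the first kind to $x_1$, which lies in no admissible set, then $c(U,U\setminus Q_v)$ becomes the ordinary cut weight of $U$.

Vertices of small surplus cannot be spread widely over the top, since we could then assemble them into a $k$-cut lighter than $\mu$:

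**Lemma 8.** *If $p_1,\dots,p_k\in W$ have pairwise incomparable representatives, then $\sum_i\varepsilon(p_i)\ge\Lambda$.*

*Proof.* Write $F_i:=F_{p_i}$ and $Q_i:=Q_{p_i}$. Let $U_i$ attain the minimum in the definition of $\varepsilon(p_i)$, and put $G_i:=U_i\setminus Q_i$. By Lemma 7 all these sets lie in $W$, and
$$c(U_i,G_i)=m(T\cup\{p_i\})+\varepsilon(p_i).\tag{5}$$

For $i\ne j$ we have $Q_i\cap F_j=\emptyset$, since a vertex $q$ in this intersection would give $F_i=F_q\subseteq F_j$. Every $F_j$ contains $T$ and $k\ge2$, so $T$ avoids each $Q_i$. Hence $T\subseteq G_i$ for all $i$.

Let $B_i:=U_i\cup G_1\cup\dots\cup G_k$. The vertex $p_i$ lies in $U_i$, but neither in $G_i$ nor in any $U_j$ with $j\ne i$. Thus $(B_1,\dots,B_k)$ is a $k$-cut with terminals $p_1,\dots,p_k$.

To estimate its weight, let $H_r$ be the set of vertices lying in at least $r$ of the sets $G_i$. We claim that
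$$c(B_1,\dots,B_k)+\sum_{r=2}^kc(H_r)\le\sum_{i=1}^kc(U_i,G_i).\tag{6}$$
Consider an edge whose tail lies in exactly $a$ and whose head lies in exactly $b$ of the $G_i$.

- If $b\ge1$, the head lies in every $B_i$. The edge is counted $\max(a-b,0)$ times on the left, and it leaves at least that many of the $G_i$.
- If $b=0$ and $a\ge1$, the edge is counted at most $1+(a-1)$ times on the left, and it leaves $a$ of the $G_i$.
- If $a=b=0$, the edge leaves no $H_r$, and if it leaves $B_i$ then it leaves $U_i$.

This proves (6). As $T\subseteq H_r\subseteq W$ for $2\le r\le k$, we obtain
$$c(B_1,\dots,B_k)\le\sum_ic(U_i,G_i)-(k-1)\,m(T).\tag{7}$$

This $k$-cut still pays for having $T$ in its top. To recover that cost, choose $S$ with $\{p_1,\dots,p_k\}\subseteq S\subseteq W$ and $c(S)\le\theta_k$. Then $(B_1\cap S,\dots,B_k\cap S)$ is a $k$-cut with the same terminals. The set $S\cup\bigcup_iB_i$ lies between $T$ and $W$, so its cut weight is at least $m(T)$. Applying (1), then (7) and (5), then (4), and finally (3), we get
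$$\begin{aligned}
\mu&\le c(B_1,\dots,B_k)+\theta_k-m(T)\\
&\le\theta_k+\sum_i\bigl(m(T\cup\{p_i\})-m(T)\bigr)+\sum_i\varepsilon(p_i)\\
&\le\theta_{2k}+\sum_i\varepsilon(p_i)\\
&\le\mu-\Lambda+\sum_i\varepsilon(p_i).
\end{aligned}$$
The assertion follows. $\square$

We now turn to the middle. Call the inclusion-minimal members of $\{F_v:v\in K\setminus X\}$ the *leaves*. A set that meets every leaf meets the representative of every vertex in $K\setminus X$, so only the leaves need our attention.

If $F$ is a leaf and $u\in F\cap K$, then $F_u\subseteq F$ by Lemma 7, and hence $F_u=F$. Each vertex of the middle therefore lies in at most one leaf. This exclusivity gives the opposite inequality to that of Lemma 8:

**Lemma 9.** *If the representatives of $v_1,\dots,v_k\in K\setminus X$ are distinct leaves, then $\sum_i\varepsilon(v_i)<\Lambda$.*

*Proof.* For $S\subseteq V$ define
$$\psi(S):=c(A\cap S,\,W\cap S)-c(S).$$
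We establish three properties of $\psi$.

First, $\psi$ is supermodular. Let $E_0:=\delta(A)\cup\delta(W)$. The term $c(A\cap S,W\cap S)$ counts exactly those edges with tail in $S\setminus Z$ that leave $S$ or belong to $E_0$. No edge of $E_0$ has its tail in $Z$, so
$$\psi(S)=w\bigl(\{uv\in E_0:u,v\in S\}\bigr)-w\bigl(\{uv\in\delta(S):u\in Z\}\bigr).$$
The first term is supermodular in $S$. The subtracted term is the cut function of a subdigraph and thus submodular.

Second, $\psi(S)\le0$ if $S\cap K=\emptyset$. In this case $\psi(S)=c(S\cap W)-c(S)$, and Lemma 6 applies because $X\subseteq K$.

Third, $\psi(S)<\Lambda$ if $S\cap R=\emptyset$. Every edge of $E_0$ leaves some $A_i$, and so does the edge $x_1x_2\notin E_0$, which has positive weight. Hence $c(A,W)<\mu$. Applying (1) to $A$, $W$ and $S$ gives
$$\psi(S)\le c(A,W)-c(A\cup S)<\mu-\overline m(R)=\Lambda.$$

Now write $F_i:=F_{v_i}$. We have seen that $F_i\cap K\subseteq Q_{v_i}$. Moreover $Q_{v_i}\cap W=\emptyset$, since the representative of a top vertex lies in $W$ while $F_i$ does not. The set $U:=A\cap F_i$ therefore satisfies
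$$T\cup\{v_i\}\subseteq U\subseteq F_i\qquad\text{and}\qquad U\setminus Q_{v_i}=W\cap F_i.$$
This shows that $\varepsilon(v_i)\le\psi(F_i)$.

For $i\ge2$ the intersection of $F_i$ with $F_1\cup\dots\cup F_{i-1}$ avoids $K$. By the first two properties,
$$\psi(F_1\cup\dots\cup F_i)\ge\psi(F_1\cup\dots\cup F_{i-1})+\psi(F_i).$$
As all the $F_i$ avoid $R$, the third property now yields
$$\sum_i\varepsilon(v_i)\le\sum_i\psi(F_i)\le\psi(F_1\cup\dots\cup F_k)<\Lambda.\qquad\square$$

Lemmas 8 and 9 say that the threshold $\Lambda/k$ distinguishes the top from the leaves, up to a few exceptions on either side. We can afford to guess these exceptions. For $L,P,P'\subseteq V_0$ let
$$Y(L,P,P'):=P'\cup\Bigl(L\setminus\bigcup_{p\in P}F_p\Bigr)$$
and
$$M(L,P,P'):=X\cup\{v\in V_0:F_v\cap Y(L,P,P')\ne\emptyset\}.$$

**Lemma 10.** *Let $L:=\{v\in V_0:\varepsilon(v)<\Lambda/k\}$. There are $P,P'\subseteq V_0$, each of size at most $k-1$, such that $M(L,P,P')$ is a guide for $(A_1,\dots,A_k)$.*

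*Proof.* For each inclusion-maximal member of $\{F_p:p\in L\cap W\}$ choose one vertex of $L\cap W$ that it represents, and let $P$ consist of these vertices. Their representatives are pairwise incomparable, so $|P|\le k-1$ by Lemma 8. By Lemma 7,
$$L\cap W\subseteq\bigcup_{p\in P}F_p\subseteq W.\tag{8}$$

From each leaf that avoids $L\cap K$ choose one vertex of $K$, and let $P'$ consist of these vertices. Their representatives are distinct leaves, and each of them has surplus at least $\Lambda/k$. So $|P'|\le k-1$ by Lemma 9.

By (8), the set $Y:=Y(L,P,P')$ avoids $W$ and contains $L\cap K$. It also contains $P'$, so it meets every leaf. Thus $K\subseteq M(L,P,P')$. On the other hand, for $v\in W$ the set $F_v$ lies in $W$ and hence avoids $Y$. So $M(L,P,P')$ is disjoint from $W$. $\square$

We can now assemble the algorithm.

*Proof of Theorem 3.* Carry out the following for both $D$ and its reverse, and for all disjoint $X,R,T\subseteq V$ with $|X|=k$, $|R|\le2k$ and $|T|\le2k-1$.

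1. Compute $F_v$, $Q_v$ and $\varepsilon(v)$ for all $v\in V_0=V\setminus(X\cup R)$. Their definitions involve only the digraph and the sets $X$, $R$ and $T$.
2. For every set $L$ of the form $\{v\in V_0:\varepsilon(v)<\tau\}$ with $\tau\in\mathbb R$, and all $P,P'\subseteq V_0$ of size at most $k-1$, apply Lemma 4 to $M(L,P,P')$ and the terminals $X$.

Return the edge set of the lightest $k$-cut found.

A digraph and its reverse have the same antichains, so every $k$-cut found yields a feasible solution. One iteration uses the orientation and the sets $X$, $R$ and $T$ chosen in this section. By Lemma 10 it encounters a guide for $(A_1,\dots,A_k)$, and Lemma 4 then returns a $k$-cut of weight $\mu$. The algorithm does not need to know $\Lambda$, since it tries all the at most $n+1$ possible sets $L$.

There are at most $2(n+1)^{5k-1}$ iterations. Each uses at most $2n$ maximum flows in its first step and at most $(n+1)^{2k-1}$ in its second. As $k\le n$, the total is $O(n^{7k-2})$. $\square$

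*Proof of Theorem 2.* A set of edges is a bicut for some pair of vertices exactly when its deletion leaves an antichain of size two. Apply Theorem 3 with $k=2$. $\square$

## 5 Linear cuts and a lower bound

In the *$(s,*,t)$-linear-3-cut problem* we are given distinct vertices $s$ and $t$ of a digraph with at least three vertices. We seek a lightest set of edges after whose deletion there is, for some vertex $r\notin\{s,t\}$, no directed path from $s$ to $r$, from $r$ to $t$, or from $s$ to $t$. A $\frac32$-approximation for this problem is an ingredient of Theorem 1, and a $\sqrt2$-approximation follows from [2].

**Corollary 11.** *The $(s,*,t)$-linear-3-cut problem can be solved in polynomial time.*

*Proof.* Obtain $D'$ from $D$ by adding a vertex $y$ and, for every vertex $v\notin\{s,t\}$ including $y$, edges $tv$ and $vs$ of weight $w(E)+1$. We claim that $C\subseteq E$ is feasible if and only if $D'-C$ has an antichain of size two. Since $E$ is feasible, a lightest global bicut of $D'$ then uses no new edge, and Theorem 2 applies.

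Suppose $D'-C$ has such an antichain. In $D'-C$ the vertex $t$ reaches every vertex, and every vertex reaches $s$. The antichain therefore contains some $r\in V\setminus\{s,t\}$, and there is no path from $r$ to $t$ or from $s$ to $r$. As $r$ reaches $s$, there is none from $s$ to $t$ either.

Conversely, let $C$ be feasible with vertex $r$. In $D-C$, let $S$ be the set of vertices reachable from $s$, and $S'$ the set of those reachable from $r$ or $s$. Both contain $s$ and avoid $t$, so no edge of $D'-C$ leaves $S\cup\{y\}$ or $S'$. As $r\notin S$ and $y\notin S'$, the set $\{r,y\}$ is an antichain. $\square$

Finally we show that the exponent in Theorem 3 has the right order of growth. We use the result of [7] that, under the Exponential Time Hypothesis, there is no computable $f$ for which the existence of a $k$-clique in an $N$-vertex graph can be decided in time $f(k)N^{o(k)}$. Our reduction uses the familiar device of counting the edges incident with $k$ vertices of equal degree; compare [5].

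**Proposition 12.** *Under the Exponential Time Hypothesis, the problem in Theorem 3 cannot be solved in time $f(k)n^{o(k)}$ for any computable $f$.*

*Proof.* Let $G$ be a graph on $N\ge k\ge2$ vertices. Put
$$b:=kN-\binom k2,\qquad h:=b+1,\qquad \beta:=h|E(G)|+b.$$
Define a digraph on $V(G)\cup E(G)\cup\{s,t\}$ with the following edges:

- $su$ and $ut$ for all $u\notin\{s,t\}$, and $ve$ whenever $v$ is an end of $e\in E(G)$, all of weight $\beta+1$;
- $te$ of weight $h$ and $es$ of weight $h+1$, for all $e\in E(G)$;
- $vs$ of weight $N-\deg v$, for all $v\in V(G)$.

We show that there is a solution of weight at most $\beta$ if and only if $G$ has a $k$-clique.

Given a $k$-clique $X$, delete $vs$ for all $v\in X$, delete $es$ for all $e$ incident with $X$, and delete $te$ for all other $e$. These edges have total weight $\beta$. A vertex of $X$ now reaches only itself, $t$, and the elements of $E(G)$ incident with $X$. So $X$ is an antichain.

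Conversely, suppose that deleting edges of total weight at most $\beta$ leaves an antichain $X$ of size $k$. Then $s$ still reaches every vertex and every vertex still reaches $t$. Hence no vertex of $X$ reaches $s$ or is reached from $t$, and $t$ does not reach $s$. For each $e\in E(G)$, at least one of $te$ and $es$ has thus been deleted. If $e$ were in $X$, both would have been deleted, which exceeds $\beta$. So $X\subseteq V(G)$.

All edges $vs$ with $v\in X$ have been deleted, and so have all edges $es$ with $e$ incident with $X$. The deleted weight is therefore at least $h|E(G)|+kN-|E(G[X])|$. This forces $X$ to be a clique. $\square$
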